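\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\bP}{\mathbf P}
\newcommand{\bX}{\mathbf X}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\bj}{\mathbf j}
\newcommand{\DD}{\mathbb D}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Optimal convergence of Euler--Poincar\'e formulae]{Optimal $L^s$ convergence of Euler--Poincar\'e formulae for Bernstein projectors}
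\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bezrukavnikov--Kazhdan--Varshavsky and Moy--Savin write certain Bernstein projectors as Euler--Poincar\'e sums over the Bruhat--Tits building, and prove that the sums converge as distributions. We treat every element of bounded depth in the Bernstein center, for every reductive group and in every characteristic. Its Euler--Poincar\'e sum is eventually constant at each regular semisimple element, and converges exponentially fast in $L^s_{\loc}$ for $1\le s<1+\epsilon(\bG)$. When the center of $\bG$ is smooth, $\epsilon(\bG)=2/h$, where $h$ is the Coxeter number. For every split group the range is the best possible. We apply the method to obtain the same integrability exponent for characters.
\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a non-archimedean local field of any characteristic, $\bG$ a connected reductive $k$-group which is not a torus, and $G=\bG(k)$. The Bernstein center \cite{BD} is the algebra of invariant distributions $z$ on $G$ such that $z\star f$ has compact support for all $f\in C_c^\infty(G)$. Its primitive idempotents, the Bernstein projectors, cut the category of smooth representations into components. Each component has a depth \cite{MP}, and the projectors of depth at most $r$ add up to an idempotent $P_{\le r}$.

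For $r\in\frac1N\mathbb N$, Bezrukavnikov--Kazhdan--Varshavsky \cite{BKV} express this idempotent as a sum over the facets of a subdivision $\cB_N$ of the building:
\begin{equation}\label{bkv}
P_{\le r}=\sum_{F\subset\cB_N}(-1)^{\dim F}e^r_F .
\end{equation}
Here $e_F^r$ is the idempotent of the Moy--Prasad group $G_{F,r^+}$. Barbasch--Ciubotaru--Moy \cite{BCM} split this formula into pieces for $r=0$, and Moy--Savin \cite{MS} do so for $r>0$. To an associate class $\cC$ of cuspidal pairs Moy--Savin attach idempotents $e_F^{\cC}$. Their main theorem says that
\begin{equation}\label{ms}
\DD^{\cC}=\sum_{F\subset\cB_N}(-1)^{\dim F}e^{\cC}_F
\end{equation}
is a central idempotent, that $\DD^{\cC}\star e^r_F=e^{\cC}_F$, and that the $\DD^{\cC}$ are orthogonal with sum $P_{\le r}$. Thus \eqref{bkv} and \eqref{ms} are instances of
\begin{equation}\label{gen}
z=\sum_{F\subset\cB_N}(-1)^{\dim F}\,z\star e^r_F .
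\end{equation}
This formula holds for every central $z$ of depth $\le r$, by which we mean $z\star P_{\le r}=z$. It underlies the description of the center by Bhattacharya--Chen \cite{BC}.

In these works the partial sums become constant after convolution with a test function. The terms, however, are functions. One can ask whether the series converges as a series of functions, and in which spaces $L^s_{\loc}(G)$.

Our goal is to answer this. Let $D$ be the Weyl discriminant and $\ell$ the absolute rank, and put $\sigma(g)=1+\big|\log_q|D(g)|\big|$. Let $\epsilon(\bG)$ be the supremum of those $\epsilon$ for which
\[
\prod_{\alpha>0}|\alpha(t)-1|^{-\epsilon}
\]
is integrable over the points $t\equiv1$ of a split maximal torus in the split form of $\bG$. If the center of $\bG$ is smooth, for instance if $\bG$ is adjoint or $\operatorname{char}k=0$, then $\epsilon(\bG)=2/h$, where $h$ is the largest Coxeter number of a simple factor. Otherwise it can be smaller: for $\mathrm{SL}_n$ in characteristic $p$ it is $(n-2+|n|_p)/\binom n2$.

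Let $z_m$ be the partial sum of \eqref{gen} over the ball of radius $m$ used in \cite{MS}. Our main result (Theorem \ref{main}) says that on any compact set $\Omega\subset G$, with suitable constants $A,c>0$:
\begin{itemize}
\item[(i)] at a regular semisimple $g$, the value $z_m(g)$ is constant for $m\ge A\sigma(g)$;
\item[(ii)] $|z_m(g)|\le A\,\sigma(g)^\ell\,|D(g)|^{-1/2}$;
\item[(iii)] $z$ is a function, and $\|z_m-z\|_{L^s(\Omega)}\le Aq^{-cm}$ for each $s$ with $1\le s<1+\epsilon(\bG)$.
\end{itemize}
There is no hypothesis on $k$ or on $\bG$. If $\bG$ is split, or quasi-split with smooth center, then (iii) fails at $s=1+\epsilon(\bG)$ for $P_{\le0}$, which is one of the distributions \eqref{ms}. For these groups, therefore,
\[
\text{all the sums \eqref{gen} converge in }L^s_{\loc}\quad\Longleftrightarrow\quad s<1+\epsilon(\bG).
\]
For the remaining groups we do not claim that the range is optimal. Nor do we claim that the factor $\sigma(g)^\ell$ in (ii) is needed.

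We compare this with earlier work. In characteristic zero, Moy--Tadi\'c \cite{MT} prove that central distributions are locally integrable; see also \cite{CT}. Also in characteristic zero, Glazer--Gordon--Hendel \cite[Theorem B]{GGH} show that characters lie in $L^s_{\loc}$ for $s<1+2/h$. They use Harish-Chandra's majorant $|D|^{-1/2}$. In positive characteristic this majorant need not even be locally integrable: for $\mathrm{SL}_2$ in characteristic $2$ it is $|\tr g|^{-1}$. Local integrability of characters in positive characteristic is proved in \cite{CGH,Ts} under restrictions on the characteristic, and in \cite{AAGKS} for cuspidal representations of $\mathrm{GL}_n$. We know of no earlier result on $L^s$ convergence of \eqref{ms}, and none giving the optimal exponent in small characteristic.

Several ideas are borrowed. The cancellation in Lemma \ref{linear} is that of \cite{BKV,MS}, with the size of the constant recorded. Statement (i) combines it with Harish-Chandra's submersion principle \cite{HCb}. Related effective results for averages of matrix coefficients are in \cite{AGKS,TO}. Lemma \ref{crofton} is a variant of Oesterl\'e's volume bound \cite{Oe}. Section \ref{sublevel} uses the description of log canonical thresholds by jets \cite{Mu,Zh} and the idea of Temkin's K\"ahler seminorm \cite{Te}. It does not use resolution of singularities.

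The paper is arranged as follows. Section \ref{prelim} sets up the truncations of the building. In section \ref{volumes} we bound the number of facets which contribute at a given $g$, and study $\epsilon(\bG)$. Section \ref{sublevel} gives a uniform estimate for sublevel sets of polynomials in positive characteristic. In section \ref{key} we deduce Proposition \ref{keyprop}, which takes the place of the integrability of $|D|^{-1/2}$. The main theorem is proved in section \ref{convergence}. Section \ref{characters} contains the application to characters.

\section{Truncations of the refined building}\label{prelim}

\subsection{Notation and preliminaries}

Let $\cO$, $\varpi$ and $\mathbb F_q$ be the ring of integers, a uniformizer and the residue field of $k$. The absolute value with $|\varpi|=q^{-1}$ is extended to $\bar k$. Moy--Prasad filtrations are normalized so that $\varpi$ has valuation $1$. Bold letters denote varieties and plain letters their $k$-points.

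Let $\Phi$ and $W$ be the absolute root system and Weyl group. The discriminant $D$ is the regular class function on $\bG$ with $D(t)=\prod_{\alpha\in\Phi}(1-\alpha(t))$ on a maximal torus. We call $g$ \emph{regular} if $D(g)\neq0$; this means that $g$ is regular semisimple. The other elements form a null set.

Fix a Haar measure on $G$, and write $e_J=1_J/\meas(J)$ for an open compact subgroup $J$. The letters $A$ and $c$ denote positive constants which may change from line to line. We write $X\ll Y$ for $X\le AY$, and $X\asymp Y$ for $X\ll Y\ll X$. Constants may depend on all data that have been fixed, but never on $g$, $m$, $R$ or a level $n$.

Fix a closed embedding of $\bG$ in a general linear group. Let $G[R]$ be the set of $x\in G$ such that the entries of $x$ and $x^{-1}$ have absolute value at most $q^R$. Then $G[R]^{-1}=G[R]$ and $G[R]G[R]\subset G[2R]$.

Fix $N\ge1$ and $r\in\frac1N\mathbb N$. Let $\cB_N$ be the reduced building $\cB$ with the refined structure of \cite{BKV,MS}. Facets are taken to be closed. Each apartment is cut by walls into products of simplices. For each affine root $\psi$, the hyperplanes $\psi=0$ and $\psi=r$ are walls. We abbreviate $e_F^r=e_{G_{F,r^+}}$ to $e_F$. Fix a chamber $C_0$ and an interior point $x_0$ of it, and set
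\[
I=G_{x_0,0},\qquad J_n=G_{x_0,n}\quad(n=1,2,\dots).
\]
The $J_n$ are normal in the Iwahori subgroup $I$.

\subsection{Exhaustions}

For a facet $F$, let $C(F)\supset F$ be the chamber first entered by the geodesic from an interior point of $F$ to $x_0$. An \emph{exhaustion} is an increasing sequence $(\Sigma_m)_{m\ge1}$ of finite $I$-stable subcomplexes of $\cB_N$ such that
\begin{itemize}
\item[(a)] $F\subset\Sigma_m$ implies $C(F)\subset\Sigma_m$;
\item[(b)] $\Sigma_m$ lies between the metric balls about $x_0$ of radii $cm$ and $Am$.
\end{itemize}

\noindent{\sc Examples.} The sets $\mathrm{Ball}(C_0,m)$ of \cite[\S6.2]{MS} form an exhaustion, because $C(F)$ is the chamber of least height containing $F$. For $x\in C_0$, the fixed point sets of the groups $G_{x,m}$ form an exhaustion by convex subcomplexes.

\smallskip
Given an exhaustion and a central $z$ of depth $\le r$, put
\begin{equation}\label{partial}
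u_m=\sum_{F\subset\Sigma_m}(-1)^{\dim F}e_F,\qquad z_m=z\star u_m .
\end{equation}
By (a), $u_m$ is the sum, over the chambers $C\subset\Sigma_m$, of
\[
\tau_C=\sum_{C(F)=C}(-1)^{\dim F}e_F .
\]

\begin{lemma}\label{linear}
We have $\tau_C\star e_{J_n}=0$ whenever $\operatorname{dist}(x_0,C)\ge An$. Hence $(u_{m+1}-u_m)\star e_{J_n}=0$ for $m\ge An$.
\end{lemma}

\begin{proof}
Work in an apartment containing $C_0$ and $C$. Write $C=\{\psi_i\ge0\}$, with one affine function $\psi_i$ of unit gradient for each wall of $C$. The gradients come from a finite set and positively span the space. So for some index, say $i=0$, we have $\psi_0(x_0)\ge c\operatorname{dist}(x_0,C)$.

For a facet $F\subset C$ let $S(F)=\{i:\psi_i|_F=0\}$. A set of indices has the form $S(F)$ exactly when it omits a wall of each simplex factor of $C$. Moreover $C(F)=C$ exactly when $\psi_i(x_0)>0$ for all $i\in S(F)$. If $C$ is far from $x_0$, the factor to which the wall $0$ belongs also has a wall with $\psi_i(x_0)<0$. The facets occurring in $\tau_C$ therefore fall into pairs $F\subset F'$ with $S(F)=S(F')\sqcup\{0\}$. The two members of a pair carry opposite signs.

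The group $G_{F',r^+}$ is generated by its normal subgroup $G_{F,r^+}$ and the root groups of those affine roots $\psi$ which equal $r$ on $F$ and exceed $r$ in the interior of $F'$. Such a $\psi$ is $\ge r$ on $C$. So $\psi-r=\sum_{i\in S(F)}c_i\psi_i$ with $c_i\ge0$ and $c_0>0$, and only finitely many values of $c_0$ occur. Thus $\psi(x_0)\ge c_0\psi_0(x_0)\ge n$, and the root group of $\psi$ lies in $J_n$. It follows that $e_{F'}\star e_{J_n}=e_F\star e_{J_n}$, so each pair cancels.
\end{proof}

For $f\in C_c^\infty(G)$, the Lemma shows that $u_m\star f$ is eventually equal to $\sum_C\tau_C\star f$, whatever the exhaustion. For convex exhaustions this limit is $P_{\le r}\star f$, by \cite[Theorem 1.6]{BKV}. Therefore
\begin{equation}\label{weak}
u_m\star f=P_{\le r}\star f\quad\text{and}\quad z_m\star f=z\star f\qquad\text{for large }m .
\end{equation}

\section{Some volume estimates}\label{volumes}

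\subsection{Coordinates defined over an extension}

Let $\bX$ be a smooth affine $k$-variety of pure dimension $n$, embedded in an affine space. A top degree form $\omega$ on $\bX_{\bar k}$ gives a measure $|\omega|$ on $X$. We say that a rational function has degree $\le d$ if it is presented as a quotient of polynomials of degree $\le d$. It is considered only at points where the denominator is nonzero.

\begin{lemma}\label{crofton}
Let $[E:k]\le d$, and let $\phi_1,\dots,\phi_n$ be rational functions of degree $\le d$ on $\bX_E$. For all $\eta_1,\dots,\eta_n>0$,
\[
\int_{\{x\in X\,:\,|\phi_i(x)|\le\eta_i\ \forall i\}}|d\phi_1\wedge\dots\wedge d\phi_n|\ \le\ A\,\eta_1\cdots\eta_n ,
\]
where $A$ depends only on $\bX$ and $d$.
\end{lemma}

\begin{proof}
Choose a $k$-basis $(b_j)$ of $E$ such that $|\sum a_jb_j|=\max|a_jb_j|$ for $a_j\in k$. Replace each denominator by its norm from $E$ to $k$. Then $\phi_i=\sum_jb_j\phi_{ij}$, where the $\phi_{ij}$ are defined over $k$ and have bounded degree. On the domain of integration $|\phi_{ij}|\le\eta_i/|b_j|$. Expanding the wedge product reduces us to the case $E=k$.

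In that case $\phi=(\phi_i):X\to k^n$ is a local isomorphism wherever the form is nonzero. Such points are isolated in their fibers, so by B\'ezout's theorem each fiber contains a bounded number of them. The change of variables formula gives the result.
\end{proof}

The constant does not depend on $E$. This matters in positive characteristic, where there are infinitely many extensions of bounded degree.

\subsection{Counting facets}

For a compact set $\Omega\subset G$ and $R\ge1$ define
\begin{equation}\label{orb}
O_R(g,\Omega)=\int_{G[R]}1_\Omega(x^{-1}gx)\,dx .
\end{equation}
Suppose that $\Omega$ contains the support of $z\star e_F$ for each of the finitely many facets $F$ in the alcove of $\cB$ containing $C_0$. These supports are stable under conjugation by $I$. Every facet of $\Sigma_m$ is $xF$ for such an $F$ and a coset $xI\subset G[Am]$, and $(z\star e_{xF})(g)=(z\star e_F)(x^{-1}gx)$. Hence
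\begin{equation}\label{count}
|z_m(g)|\le\sum_{F\subset\Sigma_m}|(z\star e_F)(g)|\ll O_{Am}(g,\Omega).
\end{equation}

\begin{lemma}\label{orbbound}
For regular $g$ and $R\ge1$ we have $O_R(g,\Omega)\ll R^\ell\,|D(g)|^{-1/2}$.
\end{lemma}

\begin{proof}
Fix a finite extension $E_0$ splitting $\bG$, and a Chevalley model over its integers, with torus $\bT$ and opposite unipotent groups $\bU,\bU^-$. There are an extension $E/E_0$ of degree at most $|W|$ and $y\in\bG(E)$ such that $\gamma=y^{-1}gy\in\bT(E)$. By the Iwasawa decomposition, and the Bruhat decomposition over the residue field, every $x\in G$ can be written
\[
x=y\,t\,u\,v\,\dot w,\qquad t\in\bT(E),\ u\in\bU(E),\ v\in\bU^-(\cO_E),\ w\in W,
\]
where the $\dot w$ are fixed integral representatives. It suffices to treat one $w$. Put $u'=\gamma^{-1}u^{-1}\gamma u$. The coordinates $t_1,\dots,t_\ell$ of $t$, and the root coordinates of $u'$ and $v$, are rational functions of $x$ of bounded degree.

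We have $x^{-1}gx=(v\dot w)^{-1}\gamma u'(v\dot w)$. If this lies in $\Omega$, then $\gamma u'$, and hence $\gamma$ and $u'$, lie in a bounded subset of $\bG(\bar k)$ which does not depend on $g$. If $x$ and $\tilde x=y\tilde t\tilde u\tilde v\dot w$ both lie in $G[R]$, then the entries of $(tu)^{-1}\tilde t\tilde u$ and of its inverse are at most $q^{AR}$. The same then holds for its torus part $t^{-1}\tilde t$. So the vector $(|t_1|,\dots,|t_\ell|)$ takes $\ll R^\ell$ values on $G[R]$.

Up to a fixed constant, Haar measure is
\[
\Big|\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_\ell}{t_\ell}\wedge du\wedge dv\Big| .
\]
The map $u\mapsto u'$ is triangular when the roots are ordered by height, and $du'=\prod_{\alpha>0}(1-\alpha(\gamma)^{-1})\,du$. As $\gamma$ is bounded, this factor has absolute value $\asymp|D(g)|^{1/2}$. Now apply Lemma \ref{crofton} to the coordinates of $(t,u',v)$, once for each value of $(|t_i|)$.
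\end{proof}

\subsection{The exponent}

Let $\bT^*$ be the split $k$-torus whose character lattice $X^*\supset\Phi$ is that of a maximal torus of $\bG$. Let $T^*_+$ be the group of its points congruent to $1$ modulo $\varpi$. Then
\begin{equation}\label{eps}
\epsilon(\bG)=\sup\Big\{\epsilon:\int_{T^*_+}|D(t)|^{-\epsilon/2}dt<\infty\Big\}.
\end{equation}
The center of $\bG$ is smooth exactly when the order of the torsion subgroup of $X^*/\mathbb Z\Phi$ is invertible in $k$.

\begin{lemma}\label{torus}
Let $\bT$ be $\bT^*$ or a maximal $k$-torus of $\bG$.
\begin{itemize}
\item[(i)] If the center of $\bG$ is smooth and $0\le\epsilon<2/h$, then $|D|^{-\epsilon/2}$ is locally integrable on $T$.
\item[(ii)] $|D|^{-1/h}$ is not integrable on any open subgroup of $T$.
\end{itemize}
In particular $\epsilon(\bG)\le2/h$, with equality if the center is smooth.
\end{lemma}

\begin{proof}
(i) Let $\Delta$ be a set of simple roots, and let $h_\alpha$ be the Coxeter number of the component of a root $\alpha$. Then $|W\alpha|=h_\alpha\,|W\alpha\cap\Delta|$, by \cite[VI.1.11, Proposition 33]{Bo}. So $\alpha$ lies in $w\Delta$ for exactly $|W|/h_\alpha$ elements $w$, and
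\[
|D(t)|^{-\epsilon/2}=\prod_{w\in W}\Big(\prod_{\alpha\in w\Delta}|\alpha(t)-1|^{-\epsilon h_\alpha/2}\Big)^{1/|W|}.
\]
By H\"older's inequality it is enough to integrate each inner product. Complete $w\Delta$ to characters $\chi_1,\dots,\chi_\ell$ spanning a sublattice whose index is invertible in $k$. On compact sets, $|d\chi_1\wedge\dots\wedge d\chi_\ell|$ is comparable to Haar measure. Apply Lemma \ref{crofton} to the functions $\chi_i-1$. Since $\epsilon h_\alpha/2<1$, the integral is bounded by a product of convergent geometric series.

(ii) Let $\Phi_1$ be the union of the components with Coxeter number $h$, and let $\ell_1$ be its rank. Then $|\Phi_1|=h\ell_1$, and the roots in $\Phi_1$ factor through a $k$-torus of dimension $\ell_1$. In a given open compact subgroup of $T$, the conditions $|\alpha(t)-1|\le q^{-n}$ for $\alpha\in\Phi_1$ therefore define a subgroup of index $\ll q^{n\ell_1}$. On it $|D|^{-1/h}\gg q^{n\ell_1}$. The integrals over these subgroups are bounded below, while their measures tend to $0$.
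\end{proof}

Now let $k=\mathbb F_q((u))$ have characteristic $p$, and put $\kappa=\overline{\mathbb F}_q$. Let $\cT$ be the group of $t\in\bT^*(\kappa[[u]])$ with $t\equiv1\bmod u$. For $\bj=(j_\alpha)\in\mathbb N^{\Phi^+}$ put $|\bj|=\sum j_\alpha$ and
\[
\cT_{\bj}=\{t\in\cT:\ord(\alpha(t)-1)\ge j_\alpha\text{ for all }\alpha>0\}.
\]
Codimensions are computed in $\bT^*(\kappa[u]/u^m)$ for large $m$.

\begin{lemma}\label{torusp}
We have $\epsilon(\bG)>0$, and $\cT_{\bj}$ has codimension at least $\epsilon(\bG)|\bj|$. The function $|D|^{-\epsilon(\bG)/2}$ is not integrable on any open subgroup of $T^*_+$.
\end{lemma}

\begin{proof}
For $t\in\cT$, the value $\chi(t)$ is defined for $\chi\in X^*\otimes\mathbb Z_p$, and
\[
\ord(\chi(t)^a-1)=\ord(\chi(t)-1)/|a|_p\qquad(a\in\mathbb Z_p).
\]
A $\mathbb Z_p$-basis $(\chi_i)$ identifies $\cT$ with $(1+u\kappa[[u]])^\ell$, algebraically at each finite level. A basis and a vector $\nu\in\mathbb R_{\ge0}^\ell$ define a \emph{box}, namely the subgroup on which $\ord(\chi_i(t)-1)\ge\nu_i$ for all $i$. It has codimension at least $\sum\nu_i$, and its $k$-points have measure $\asymp q^{-\sum\nu_i}$. On the box, a root $\alpha=\sum a_i\chi_i$ satisfies
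\[
\ord(\alpha(t)-1)\ \ge\ \nu(\alpha):=\min_{a_i\ne0}\ \nu_i/|a_i|_p .
\]
The function $\sum_{\alpha>0}\nu(\alpha)$ is finite and upper semicontinuous on the compact space of pairs (basis, $\nu$) with $\sum\nu_i=1$. So it attains a maximum, which we write as $1/\epsilon_0$.

Given $\bj$, the formula $\|\chi\|^{-1}=\min_{t\in\cT_{\bj}}\ord(\chi(t)-1)$ defines an ultrametric norm on $X^*\otimes\mathbb Z_p$. Some $\mathbb Z_p$-basis is orthogonal for it, since any two norms have a common orthogonal basis \cite[Ch.~II, \S1]{We}. Take $\nu_i=\|\chi_i\|^{-1}$. The resulting box contains $\cT_{\bj}$, and $\nu(\alpha)=\|\alpha\|^{-1}\ge j_\alpha$. Hence $\sum\nu_i\ge\epsilon_0|\bj|$. Thus $\cT_{\bj}$ has codimension at least $\epsilon_0|\bj|$, and its $k$-points have measure $\ll q^{-\epsilon_0|\bj|}$. Summing over $\bj$, we see that the integral in \eqref{eps} converges for $\epsilon<\epsilon_0$.

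Finally, take a pair at which the maximum is attained, and replace $\nu$ by $n\nu$. The box meets a given open subgroup of $T^*_+$ in a set of measure $\asymp q^{-n}$, on which $|D|^{-\epsilon_0/2}\ge q^n$. So the integral diverges at $\epsilon_0$, and $\epsilon_0=\epsilon(\bG)$.
\end{proof}

\noindent{\sc Example.} Let $\bG$ be absolutely quasisimple and simply laced, in characteristic $p$. Let $d_1,\dots,d_\ell$ be the elementary divisors of $\mathbb Z\Phi$ in $X^*$, and put $\epsilon_1=\sum_i|d_i|_p/|\Phi^+|$. Then $\epsilon(\bG)=\epsilon_1$. Indeed, consider
\[
b(\bj)=\log_q[T^*_+:T^*_+\cap\cT_{\bj}]-\epsilon_1|\bj| .
\]
It is bounded on the constant vectors $\bj$. It satisfies $b(\max(\bj,\bj'))+b(\min(\bj,\bj'))\le b(\bj)+b(\bj')$. So on any cube $[0,n]^{\Phi^+}$ it has a largest minimizer, which is $W$-invariant and hence constant. Thus $b$ is bounded below, and the claim follows. For $\mathrm{SL}_n$ we get $(n-2+|n|_p)/\binom n2$.

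\section{Sublevel sets in positive characteristic}\label{sublevel}

In this section $\operatorname{char}k=p>0$, and $x=(x_1,\dots,x_n)$ are variables. For $f\in\kappa[[u]][x]$, let $\cd_m(f)$ be the codimension in $(\kappa[u]/u^m)^n$ of
\[
Z_m(f)=\{x: x\equiv0\bmod u,\ f(x)\equiv0\bmod u^m\}.
\]
We fix $\bar f\in\kappa[x]$ and $\theta>0$, and assume
\begin{equation}\label{hyp}
\cd_m(\bar f)\ge\theta m\qquad\text{for all }m\ge1 .
\end{equation}
For a polynomial over $\bar k$, we write $\|\cdot\|$ for the largest absolute value of a coefficient.

\subsection{Polynomial maps into a sublevel set}

\begin{lemma}\label{box}
Let $E/k$ be finite, and let $f\in\cO_E[x]$ have reduction $\bar f$. Let $\Psi:\mathbb A^n\to\mathbb A^n$ be a polynomial map over $E$ whose coefficients all have absolute value $<1$. Then
\[
|\Jac\Psi(0)|\le\|f\circ\Psi\|^\theta .
\]
\end{lemma}

\begin{proof}
Write $E=\mathbb F_{q'}((u))$. Suppose that $f\circ\Psi\equiv0\bmod u^m$ with $m\ge1$, and that $\Jac\Psi(0)$ has finite order $e$. By \eqref{hyp} it suffices to prove $e\ge\cd_m(f)\ge\cd_m(\bar f)$.

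Let $Q$ be a large power of $q'$. The polynomial $\Jac\Psi$ is nonzero modulo $u^{e+1}$, so its values have order at most $e$ on at least half of $\mathbb F_Q[[u]]^n$. By change of variables and B\'ezout's theorem, the image of $\Psi$ in $\mathbb F_Q[[u]]^n$ has measure at least $cQ^{-e}$, with $c$ independent of $Q$. Thus $Z_m(f)$ has at least $cQ^{mn-e}$ points over $\mathbb F_Q$. Letting $Q\to\infty$ gives the first inequality.

For the second, let $f_\lambda$ be obtained from $f$ by substituting $\lambda u$ for $u$. Then $f_0=\bar f$. Let $Z$ be an irreducible component of $Z_m(f)$, and consider the closure of
\[
\{(\lambda,x(\lambda u)):\lambda\in\kappa,\ x(u)\in Z\}.
\]
It is irreducible of dimension $\dim Z+1$, and it contains $(0,0)$. Its fiber over $\lambda$ lies in $Z_m(f_\lambda)$. The fiber over $0$ is nonempty, so it has dimension $\dim Z$.
\end{proof}

\subsection{A uniform estimate}

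Let $\bX$ be as in Lemma \ref{crofton}, and fix a finite extension $E/k$. Let $\xi=(\xi_1,\dots,\xi_n)$ be rational functions on $\bX_E$. Let $Y\subset X$ be an open compact set on which they are defined and $|\xi_i|<1$. Give $Y$ the measure $\mu=|d\xi_1\wedge\dots\wedge d\xi_n|$.

\begin{prop}\label{uniform}
Let $d\ge1$ and $0<\theta'<\theta$. Then
\[
\mu\{y\in Y:|f(\xi(y))|\le\eta\}\ll\eta^{\theta'},
\]
uniformly for $\eta>0$ and for $f\in\cO_E[x]$ of degree $\le d$ with reduction $\bar f$.
\end{prop}

\begin{proof}
Suppose not. Then there are such polynomials $f_j$ and numbers $\eta_j\to0$ for which the sets $Y_j=\{|f_j\circ\xi|\le\eta_j\}$ have measure at least $\eta_j^{\theta'}$. We shall construct maps $\Psi$ which contradict Lemma \ref{box}.

\smallskip
\noindent{\sc Step 1: a limiting valuation.} Let $\mathsf f$ be the polynomial of degree $d$ in $x$ with indeterminate coefficients. Let $\mathcal R_0$ be the $\mathbb F_p$-algebra generated by all $p$-power roots of these coefficients, and put $\mathcal R=\mathcal R_0[x]$. This is a countable ring. Specializing $\mathsf f$ to $f_j$ and $x$ to $\xi$ turns $H\in\mathcal R$ into a function $H^{(j)}$ on $Y$, with $|H^{(j)}|\le1$. Its degree is bounded independently of $j$. It is defined over a field $E^{1/p^b}$, finite over $k$, where $b$ depends only on $H$.

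For $\phi\in\mathcal R^n$ let $J_\phi=\det(\partial\phi_i/\partial x_l)$. Given $\phi$ and an integer $B\ge1$, consider the subset of $Y$ on which
\begin{equation}\label{bad}
|J_\phi^{(j)}|\ge\eta_j^B\qquad\text{and}\qquad\prod_i|\phi_i^{(j)}|\le\eta_j^{\theta'+1/B}\,|J_\phi^{(j)}| .
\end{equation}
On this set the second inequality remains true if $|\phi_i^{(j)}|$ is replaced by $\rho_i=\max(|\phi_i^{(j)}|,\eta_j^{B+\theta'+1})$. The vector $(\rho_i)$ takes $\ll|\log\eta_j|^n$ values. On the part where it has a given value, Lemma \ref{crofton} yields $\int|J_\phi^{(j)}|\,d\mu\ll\prod\rho_i$. So the set \eqref{bad} has measure
\[
\ll|\log\eta_j|^n\,\eta_j^{\theta'+1/B}=o(\eta_j^{\theta'}).
\]
There are countably many pairs $(\phi,B)$. We can therefore choose $y_j\in Y_j$ so that, for each pair, $y_j$ avoids \eqref{bad} when $j$ is large. After passing to a subsequence, the limit
\[
v(H)=\lim_j\frac{\log|H^{(j)}(y_j)|}{\log\eta_j}\in[0,\infty]
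\]
exists for every $H\in\mathcal R$. It satisfies $v(HH')=v(H)+v(H')$ and $v(H+H')\ge\min(v(H),v(H'))$. Moreover $v(\mathsf f)\ge1$, and
\begin{equation}\label{star}
\sum_iv(\phi_i)\le v(J_\phi)+\theta'\qquad\text{for all }\phi .
\end{equation}

Let $\mathfrak q$ be the prime ideal $\{v=\infty\}$, and $L_0$ the fraction field of $\mathcal R_0/(\mathfrak q\cap\mathcal R_0)$. This field is perfect. The function $v$ and the inequality \eqref{star} pass to $L_0[x]$. Suppose that $v(H)=\infty$ for some nonzero $H\in L_0[x]$, and take $H$ of least degree. It is not a $p$-th power, so some $\partial H/\partial x_l$ is nonzero, and this derivative has finite value. Then \eqref{star} fails for the tuple formed by $H$ and the $x_i$ with $i\ne l$. Hence $v$ defines a real valuation of the field $L=L_0(x)$, and $L$ is the residue field of $\mathcal R_{\mathfrak q}$.

\smallskip
\noindent{\sc Step 2: almost optimal coordinates.} For $\phi\in L_0[x]^n$ with $J_\phi\ne0$, put $w(\phi)=\sum v(\phi_i)-v(J_\phi)$. By \eqref{star}, $w\le\theta'$. Fix $\delta>0$, and choose $\phi$ with $w(\phi)\ge\sup w-\delta$. Since $J_\phi\neq0$, the extension $L/L_0(\phi)$ is finite and separable.

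Put $\vartheta_i=\phi_i\,\partial/\partial\phi_i$. If $H$ is a polynomial with $\vartheta_iH\ne0$, then replacing $\phi_i$ by $H$ changes $w$ by $v(H)-v(\vartheta_iH)$. Therefore
\[
v(\vartheta_iH)\ge v(H)-\delta
\]
for all polynomials $H$. By the quotient rule this holds for all $H\in L$.

The joint eigenspaces of the $\vartheta_i$ are the spaces $L^p\phi^{\mathbf a}$, with $0\le a_i<p$, and their sum is $L$. The projections onto them are polynomials over $\mathbb F_p$ in the $\vartheta_i$, of degree $n(p-1)$. So they lower $v$ by at most $n(p-1)\delta$. Iterating $b$ times gives
\begin{equation}\label{frob}
H=\sum_{0\le a_i<p^b}\phi^{\mathbf a}H_{\mathbf a}^{p^b},\qquad v(\phi^{\mathbf a}H_{\mathbf a}^{p^b})\ge v(H)-n(p^b-1)\delta .
\end{equation}

By separability there is a unique $L_0$-algebra homomorphism
\[
\tau:L\to L[[t_1,\dots,t_n]],\qquad\tau(H)=\sum_{\mathbf c}\tau_{\mathbf c}(H)\,t^{\mathbf c},
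\]
with $\tau_0(H)=H$ and $\tau(\phi_i)=\phi_i(1+t_i)$. For $\mathbf c\ne0$ choose $b$ with $|\mathbf c|<p^b\le p|\mathbf c|$. Then $\tau_{\mathbf c}(H)=\sum_{\mathbf a}\binom{\mathbf a}{\mathbf c}\phi^{\mathbf a}H_{\mathbf a}^{p^b}$, so \eqref{frob} gives
\begin{equation}\label{taylor}
v(\tau_{\mathbf c}(H))\ge v(H)-np\,\delta\,|\mathbf c| .
\end{equation}

\smallskip
\noindent{\sc Step 3: specialization.} Take an integer $M>1+1/\delta$. Let $\Psi_l\in L[t]$ consist of the terms of degree $<M$ in $\tau(x_l)$. Give each $t_i$ the value $\beta=(np+1)\delta$. By \eqref{taylor}, a term of degree $e$ in $\Psi_l$ has value at least $e\delta$. The same then holds for $\mathsf f\circ\Psi$, so its terms of degree $\ge M$ have value $>1$. Its terms of degree $<M$ are those of $\tau(\mathsf f)$, and by \eqref{taylor} they have value at least $v(\mathsf f)\ge1$. Finally, $\Jac\Psi(0)=\det(\vartheta_ix_l)=\phi_1\cdots\phi_n/J_\phi$ has value $w(\phi)\le\theta'$.

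Lift the coefficients of $\Psi$ to $\mathcal R_{\mathfrak q}$, lifting the constant terms to the $x_l$. For large $j$ the lifts can be evaluated at $(f_j,\xi(y_j))$. Do so, and substitute $\lambda_jt$ for $t$, where $\lambda_j\in k$ and $|\lambda_j|\asymp\eta_j^\beta$. We obtain polynomial maps $\Psi^{(j)}$ over a finite extension of $E$. For large $j$ their coefficients have absolute value $<1$, and
\[
\|f_j\circ\Psi^{(j)}\|\le\eta_j^{1-o(1)},\qquad|\Jac\Psi^{(j)}(0)|\ge\eta_j^{\theta'+n\beta+o(1)} .
\]
Lemma \ref{box} now gives $\theta'+n\beta\ge\theta$. This is false when $\delta$ is small.
\end{proof}

\section{A Key Proposition}\label{key}

Throughout this section $0\le\epsilon<\epsilon(\bG)$.

\begin{lemma}\label{parabolic}
Suppose $\operatorname{char}k>0$. Let $\bP$ be a parabolic $k$-subgroup, possibly $\bG$, and let $b_0\in P$. There is a neighborhood $Y$ of $b_0$ in $P$ such that
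\[
\int_Y|D(vb)|^{-\epsilon/2}\,db
\]
is bounded for $v$ in a neighborhood of $1$ in $G$.
\end{lemma}

\begin{proof}
Over a finite extension $E$ we can write $b_0=t_0u_0$ in a Borel subgroup $\bT\bU\subset\bP_E$, with $\bT$ split. For $\lambda\in k$ and $x=(x',x'',x''')$ put
\[
b_\lambda(x)=u^-(\lambda x')\cdot t_0\,t(x'')\cdot u_0\,u(x''').
\]
Here $u^-$ parametrizes the product of the negative root groups in $\bP_E$, and $u$ parametrizes $\bU$, both by root coordinates. The point $t(x'')\in\bT$ has coordinates $1+x''_i$. For $\lambda\ne0$, the map $b_\lambda$ is an open immersion into $\bP_E$ of a neighborhood of $0$, and $b_\lambda(0)=b_0$.

For a large fixed integer $e$ and any $a\in E^\times$, the function
\[
f_{v,\lambda}(x)=a\prod_i(1+x_i'')^e\cdot D(v\,b_\lambda(x))
\]
is a polynomial of bounded degree. Its coefficients are continuous in $(v,\lambda)\in G\times k$. Choose $a$ so that $\|f_{1,0}\|=1$, and let $\bar f$ be the reduction of $f_{1,0}$. When $v=1$ and $\lambda=0$,
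\[
D(v\,b_\lambda(x))=\prod_{\alpha\in\Phi}\big(1-\alpha(t_0)\,\alpha(t(x''))\big).
\]
Scale each factor to have norm $1$. Its reduction in $\kappa[[x]]$ is then either a unit or a nonzero constant times $1-\alpha(t(x''))$. So $\bar f$ divides $D(t(x''))$ in $\kappa[[x]]$. Consequently, if $x\equiv0\bmod u$ and $\ord\bar f(x)\ge m$, then $t(x'')\in\cT_{\bj}$ for some $\bj$ with $|\bj|=\lceil m/2\rceil$. By Lemma \ref{torusp}, hypothesis \eqref{hyp} holds with $\theta=\epsilon(\bG)/2$.

Fix $\lambda\ne0$ so small that $f_{v,\lambda}$ is integral with reduction $\bar f$ for all $v$ near $1$. Let $\xi$ be the inverse of $b_\lambda$, and $Y$ a small open compact neighborhood of $b_0$. On $Y$ the measure $\mu$ is comparable to $db$. Apply Proposition \ref{uniform} with $\epsilon/2<\theta'<\theta$, and sum over the level sets of $|D(vb)|$.
\end{proof}

\begin{prop}\label{keyprop}
In any characteristic, for $\Omega\subset G$ compact and $R\ge1$,
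\[
\int_\Omega O_R(g,\Omega)\,|D(g)|^{-\epsilon/2}\,dg\ll R^\ell .
\]
\end{prop}

\begin{proof}
{\sc Case} $\operatorname{char}k=0$. By Lemma \ref{orbbound} it suffices to show that $|D|^{-(1+\epsilon)/2}$ is integrable on $\Omega$. We argue as in \cite{GGH}. There are finitely many conjugacy classes of maximal tori $T$. On each, the function $|D(t)|^{1/2}\int_{T\backslash G}1_\Omega(x^{-1}tx)\,dx$ is bounded and vanishes off a compact set \cite{HCa}. The claim follows from Weyl's integration formula and Lemma \ref{torus}.

\smallskip
{\sc Case} $\operatorname{char}k>0$. Fix a maximal split torus $\mathbf S$ and a minimal parabolic $k$-subgroup containing it. Let $S^+$ be the set of $a\in S$ with $|\alpha(a)|\ge1$ for all positive $k$-roots. Let $\delta(a)\ge1$ be the modulus of $a$ on the unipotent radical. By the Cartan decomposition there is a compact set $K$ such that $G[R]$ is covered by $\ll R^\ell$ sets $KaK$ with $a\in S^+$, and $\meas(KaK)\ll\delta(a)$. The integral in question equals
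\[
\int_{G[R]}\int_{\Omega\cap x\Omega x^{-1}}|D(g)|^{-\epsilon/2}\,dg\,dx .
\]
After enlarging $\Omega$, it is thus enough to show that
\begin{equation}\label{cone}
\delta(a)\int_{\Omega\cap a\Omega a^{-1}}|D(g)|^{-\epsilon/2}\,dg\quad\text{is bounded for }a\in S^+ .
\end{equation}

Suppose that \eqref{cone} tends to $\infty$ along a sequence $a_j$. We may assume that for each simple $k$-root $\alpha$, either $|\alpha(a_j)|$ is bounded or it tends to $\infty$. Let $P=MU$ be the standard parabolic subgroup whose Levi factor corresponds to the bounded ones. Changing $a_j$ by bounded factors and enlarging $\Omega$ again, we may assume that $a_j$ is central in $M$.

If $g_j\in\Omega\cap a_j\Omega a_j^{-1}$, the block $\mathfrak p\to\mathfrak u^-$ of $\Ad(g_j)$ tends to $0$. So every limit point of such a sequence normalizes $\mathfrak p$, and hence lies in $P$. For large $j$, then, every $g\in\Omega\cap a_j\Omega a_j^{-1}$ has the form $vb$, with $v\in U^-$ and $b$ in a fixed compact set $\mathcal P\subset P$. The element
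\[
a_j^{-1}va_j=(a_j^{-1}ga_j)(a_j^{-1}ba_j)^{-1}
\]
lies in a fixed compact set $\mathcal V\subset U^-$. The sets $a_j\mathcal Va_j^{-1}$ shrink to $1$, and have measure $\ll\delta(a_j)^{-1}$. On $U^-\mathcal P$, Haar measure is comparable to $dv\,db$. Cover $\mathcal P$ by finitely many of the sets $Y$ of Lemma \ref{parabolic}. This bounds \eqref{cone} for large $j$, a contradiction.
\end{proof}

\section{Convergence of Euler--Poincar\'e sums}\label{convergence}

\subsection{Averages over conjugacy classes}

For $g\in G$, let $\mu_g$ be the image of the Haar probability measure of $I$ under $x\mapsto xgx^{-1}$.

\begin{lemma}\label{submersion}
Let $\Omega\subset G$ be compact. For regular $g\in\Omega$, for $n\ge A\sigma(g)$, and for every facet $F$,
\[
e_{J_n}\star\mu_g\star e_F=\mu_g\star e_F .
\]
\end{lemma}

\begin{proof}
Both $\mu_g$ and $J_n$ are invariant under conjugation by $I$, so we may take $F$ in a fixed apartment containing $C_0$. Let $y$ be an interior point of $F$. Among the finitely many minimal parabolic subgroups attached to the apartment, choose $P$ so that its roots are nonnegative on $y-x_0$. Then $Q=P\cap G_{x_0,r^+}$ is contained in $G_{F,r^+}$. It is therefore enough to show that the image of Haar measure under
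\[
f_g:I\times Q\to G,\qquad(x,b)\mapsto xgx^{-1}b,
\]
is left invariant under $J_n$.

Put $\gamma=xgx^{-1}$. Up to translations, the differential of $f_g$ is
\[
L_\gamma:\mathfrak g\oplus\mathfrak p\to\mathfrak g,\qquad(X,Y)\mapsto(\Ad\gamma^{-1}-1)X+Y .
\]
This is onto for every regular $\gamma\in\bG(\bar k)$; see \cite{HCb}. We recall the reason. Let $\bT\ni\gamma$ be a maximal torus, in a Borel subgroup $\bT\bU$. A linear form which kills the image kills all root spaces of $\bT$. By the Bruhat decomposition, $\bP$ contains $u\bT u^{-1}$ for some $u\in\bU(\bar k)$. So the form kills $\Ad(u)\mathfrak t$, hence $\mathfrak t$, and it is zero.

By the Nullstellensatz, a power of $D(\gamma)$ lies in the ideal generated by the maximal minors of $L_\gamma$. Cover $\Omega\times I\times Q$ by finitely many disjoint products of small balls in analytic charts. We can arrange that in these charts the Haar measures are multiples of Lebesgue measure, and that each $f_g$ is a map $\cO^a\to\cO^{a'}$ given by power series with integral coefficients. By what was just said, the differential $L$ at any point $y_0$ satisfies $\Lambda:=L\cO^a\supset\varpi^e\cO^{a'}$, for an integer $e\ll\sigma(g)$ independent of $y_0$. Then
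\[
f_g(y_0+\varpi^{e+1}y')=f_g(y_0)+\varpi^{e+1}(Ly'+\cdots),
\]
where the dots stand for a power series with coefficients in $\varpi\Lambda$. By Hensel's lemma, $f_g$ carries Lebesgue measure on $y_0+\varpi^{e+1}\cO^a$ to a multiple of Lebesgue measure on $f_g(y_0)+\varpi^{e+1}\Lambda$. So in each chart the image measure is invariant under translation by $\varpi^{2e+1}\cO^{a'}$. Left multiplication by $J_n$ moves points of a chart by $\ll q^{-cn}$, and the Lemma follows.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{main}
Let $k$ be a non-archimedean local field and $\bG$ a connected reductive $k$-group which is not a torus. Let $z$ be an element of depth $\le r$ in the Bernstein center, for example one of the distributions $\DD^{\cC}$. Let
\[
z_m=\sum_{F\subset\Sigma_m}(-1)^{\dim F}\,z\star e_F
\]
be its Euler--Poincar\'e sums over an exhaustion of $\cB_N$, and let $\Omega\subset G$ be compact.
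\begin{itemize}
\item[(i)] For regular $g\in\Omega$, the value $z_m(g)$ is independent of $m\ge A\sigma(g)$. Denote it by $z(g)$.
\item[(ii)] For regular $g\in\Omega$ and all $m$, we have $|z_m(g)|\ll\sigma(g)^\ell|D(g)|^{-1/2}$.
\item[(iii)] The function $z(g)$ represents the distribution $z$. If $1\le s<1+\epsilon(\bG)$, there is $c>0$ such that
\[
\|z_m-z\|_{L^s(\Omega)}\ll q^{-cm}.
\]
\item[(iv)] Suppose that $\bG$ is split, or is quasi-split with smooth center. Then $P_{\le0}$ is not in $L^{1+\epsilon(\bG)}$ on any neighborhood of $1$.
\end{itemize}
\end{thm}

\noindent{\sc Remark.} Let $\mathcal N$ be the associate class of a chamber with the trivial character. Then $\DD^{\mathcal N}$ is the projector onto depth $<r$ \cite[\S1]{MS}. It equals $P_{\le0}$ when $r=1/N$ and $N$ is large. So (iv) shows that the range in (iii) is optimal already for the sums \eqref{ms}.

\begin{proof}
Enlarge $\Omega$ so that \eqref{count} holds. Put $\zeta_m=z_{m+1}-z_m$. This function is invariant under conjugation by $I$, so $\zeta_m(g)=(\mu_{g^{-1}}\star\zeta_m)(1)$. It is a linear combination of the functions $e_F\star z$. Note that $D(g^{-1})=D(g)$. By Lemma \ref{submersion} there is $n\ll\sigma(g)$ with
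\[
\zeta_m(g)=(e_{J_n}\star\mu_{g^{-1}}\star\zeta_m)(1)=(\mu_{g^{-1}}\star\zeta_m\star e_{J_n})(1).
\]
By Lemma \ref{linear} this vanishes for $m\ge An$, which proves (i).

For (ii) we may assume $m\ll\sigma(g)$, by (i). Then \eqref{count} and Lemma \ref{orbbound} give the bound.

For (iii), write $s=1+\epsilon$, and choose $\epsilon'$ with $\epsilon<\epsilon'<\epsilon(\bG)$. Since $|D|$ is bounded on $\Omega$, part (i) shows that for large $m$ the function $\zeta_m$ vanishes at all regular $g\in\Omega$ with $|D(g)|>q^{-cm}$. By \eqref{count} and Lemma \ref{orbbound},
\[
|\zeta_m(g)|^{s}\ll O_{Am}(g,\Omega)\cdot m^{\ell\epsilon}\,|D(g)|^{-\epsilon/2}.
\]
Applying Proposition \ref{keyprop} with $\epsilon'$, we get
\begin{equation}\label{final}
\begin{aligned}
\int_\Omega|\zeta_m|^s&\ll m^{\ell\epsilon}\,q^{-cm(\epsilon'-\epsilon)/2}\int_\Omega O_{Am}(g,\Omega)\,|D(g)|^{-\epsilon'/2}\,dg\\
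&\ll m^{\ell s}\,q^{-cm(\epsilon'-\epsilon)/2}.
\end{aligned}
\end{equation}
So $z_m$ converges exponentially fast in $L^s(\Omega)$, necessarily to its pointwise limit. By \eqref{weak} the limit represents $z$.

For (iv) we use \cite[Theorem 1.14]{BKV}: on the open set of topologically unipotent elements, $P_{\le0}$ is a positive multiple of the Steinberg character. Let $B=TU$ be a Borel subgroup. The Steinberg character is the alternating sum of the characters of $C^\infty(G/P)$ over $P\supset B$. At a regular compact element $t$, the character of $C^\infty(G/P)$ is the sum, over the fixed points of $t$ in $G/P$, of $|\det(1-t)|^{-1}$ computed on the tangent space \cite{vD}.

For $t\in T$, the fixed points are the conjugates of $P$ which contain $T$. One with Levi factor $M\supset T$ contributes $|D_M(t)|^{1/2}|D(t)|^{-1/2}$, where $D_M$ is the discriminant of $M$. If $M\neq T$, then $D_M(t)\to0$ as $t\to1$. Hence
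\[
|P_{\le0}(t)|\gg|D(t)|^{-1/2}
\]
for regular $t$ in a small open subgroup $T'$ of $T$.

Let $J$ be an open compact subgroup of $G$, and take $T'\subset J$. The substitution $u\mapsto t^{-1}u^{-1}tu$ on $U$ gives $\int_{T\backslash G}1_J(x^{-1}tx)\,dx\gg|D(t)|^{-1/2}$ for $t\in T'$. The term of $T$ in Weyl's integration formula now gives
\[
\int_J|P_{\le0}(g)|^s\,dg\gg\int_{T'}|D(t)|^{-(s-1)/2}\,dt .
\]
For $s=1+\epsilon(\bG)$ the right side is infinite. This follows from Lemma \ref{torus} if the center is smooth, and from Lemma \ref{torusp} in the remaining split cases.
\end{proof}

\subsection{Other projectors}

The threshold $1+2/h$ is not special to $P_{\le0}$. The next statement applies to every $P_{\le r}$, and to the projector of every principal series component.

\begin{prop}
Let $\bG$ be quasi-split and absolutely quasisimple. Let $z$ be a central idempotent of depth $\le r$ which acts nontrivially on some principal series representation. If $z\in L^s_{\loc}(G)$, then $s\le1+2/h$.
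\end{prop}

\begin{proof}
Assume $s>1$. By the Plancherel formula \cite{Wa}, $(z\star e_{J_n})(1)$ is the integral of $\dim\pi^{J_n}$ over the tempered $\pi$ on which $z$ acts as $1$. These include a family of unitary principal series of positive Plancherel measure. For large $n$ its members have $\dim\pi^{J_n}=|J_n\backslash G/B|$. Hence
\begin{equation}\label{lower}
\frac1{\meas J_n}\int_{J_n}|z|\gg q^{n|\Phi^+|}.
\end{equation}

By Proposition \ref{keyprop}, some negative power of $|D|$ is integrable on $I$. By H\"older's inequality we can therefore choose $A_0$ so that the part of $J_n$ where $\sigma>A_0n$ contributes $\ll\meas J_n$ to $\int_{J_n}|z|$. Let $J_n'$ be the rest of $J_n$. By Theorem \ref{main}(i) and \eqref{count}, there is $R\ll n$ such that $|z|\ll O_R(\cdot,\Omega)$ on $J_n'$, with $\Omega$ independent of $n$. Put $O(g)=O_{2R}(g,J_n)$, which is positive on $J_n$. Since $z$ is invariant,
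\[
\int_{J_n'}\frac{|z|^{s+1}}{O}\ll\int_\Omega|z(g)|^s\int_{G[R]}\frac{1_{J_n}(xgx^{-1})}{O(xgx^{-1})}\,dx\,dg .
\]
The inner integral is at most $1$, because $O(xgx^{-1})\ge O_R(g,J_n)$ for $x\in G[R]$. So the left side is bounded.

The Iwahori factorization gives $\meas(J_n\cap xJ_nx^{-1})\ll\meas(J_n)/\meas(IxI)$. Since $G[2R]$ meets $\ll n^\ell$ double cosets of $I$, we get $\int_{J_n}O\ll n^\ell\meas J_n$. By H\"older's inequality,
\[
\int_{J_n'}|z|\le\Big(\int_{J_n'}\frac{|z|^{s+1}}O\Big)^{\frac1{s+1}}\Big(\int_{J_n}O\Big)^{\frac1{s+1}}(\meas J_n)^{\frac{s-1}{s+1}}\ll n^\ell\,(\meas J_n)^{\frac s{s+1}} .
\]
Now $\meas J_n\asymp q^{-n\dim\bG}$. Comparison with \eqref{lower} gives $s+1\le\dim\bG/|\Phi^+|=2+2/h$.
\end{proof}

\section{Characters}\label{characters}

\subsection{Review of work of Meyer--Solleveld}

Take $N=1$ and $r\in\mathbb N$. Let $(\pi,V)$ be admissible, and suppose that $\Sigma_m$ is convex. Meyer--Solleveld \cite[\S2]{MeS} prove that $\pi(u_m)$ is a projection onto $\sum_{F\subset\Sigma_m}V^{G_{F,r^+}}$. They also prove that the cellular chain complex of $\Sigma_m$ with coefficients $V^{G_{F,r^+}}$ is a resolution of this space. If $g$ stabilizes $\Sigma_m$, their Lefschetz formula \cite[\S4]{MeS} follows:
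\begin{equation}\label{lef}
\tr\big(\pi(g)\pi(u_m)\big)=\sum_{F\subset\Sigma_m,\ gF=F}\pm\tr\big(\pi(g)\mid V^{G_{F,r^+}}\big).
\end{equation}

\subsection{The integrability exponent of characters}

The following extends \cite[Theorem B(2)]{GGH} to positive characteristic. For the groups of Theorem \ref{main}(iv), the Steinberg representation shows that the range is optimal.

\begin{thm}
The character $\Theta_\pi$ of a smooth representation $\pi$ of finite length lies in $L^s_{\loc}(G)$ for $1\le s<1+\epsilon(\bG)$.
\end{thm}

\begin{proof}
We work near an element $g_0\in G$.

\smallskip
{\sc Case} $g_0$ fixes a point $x\in\cB$. Take $N=1$, an integer $r$ exceeding the depths of the constituents of $\pi$, and $C_0\ni x$. Let $\Sigma_m$ be the fixed point set of $G_{x,m}$. It is convex, and stable under the open subgroup $\operatorname{Stab}(x)$. By \eqref{weak}, the functions $\theta_m(g)=\tr(\pi(g)\pi(u_m))$ converge to $\Theta_\pi$ as distributions.

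Let $g$ run over a compact neighborhood of $g_0$ in $\operatorname{Stab}(x)$. The stabilizer of a facet is compact modulo the center, so the conjugates of such $g$ which stabilize a given facet lie in a compact set. By \eqref{lef} and the argument for \eqref{count}, we get $|\theta_m(g)|\ll O_{Am}(g,\Omega)$ for a suitable compact $\Omega$. For regular $g$ and $m\ge A\sigma(g)$, Lemmas \ref{submersion} and \ref{linear} give, with a suitable $n$,
\[
\theta_{m+1}(g)-\theta_m(g)=\tr\pi\big(\mu_g\star(u_{m+1}-u_m)\star e_{J_n}\big)=0 .
\]
These are the only two properties used in \eqref{final}. So $\theta_m$ converges in $L^s$ near $g_0$.

\smallskip
{\sc Case} $g_0$ fixes no point. We follow Casselman \cite{Ca}. By \cite{De}, $g_0$ determines a proper parabolic subgroup $P=MU$ with the following properties: $g_0$ lies in $M$, it is compact modulo the center of $M$, and it contracts $U$ and expands $U^-$. Thus $g_0$ moves some point $y$ of the extended building of $M$ by a central translation. Let $M'$ be the open set of $\gamma\in M$ with $\gamma y=g_0y$. Its elements determine the same $P$ and $M$. The map
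\[
\varphi:G\times M'\to G,\qquad(x,\gamma)\mapsto x\gamma x^{-1},
\]
is a submersion. By invariance, $\varphi^*\Theta_\pi=1\otimes\theta$ for a distribution $\theta$ on $M'$. We claim that $\theta$ is the character of the unnormalized Jacquet module $\pi_U$.

Let $J=G_{y,n}$, with Iwahori factorization $J^-J_MJ^+$, and let $\gamma\in M'$. Then $\gamma$ normalizes $J_M$, and $\gamma J^+\gamma^{-1}\subset J^+$ and $\gamma^{-1}J^-\gamma\subset J^-$. The map $J\times^{J_M}\gamma J_M\to J\gamma J$ induced by $\varphi$ is injective, since an element determines its pair of opposite parabolic subgroups. Its Jacobian is the constant $|\det(1-\Ad\gamma)_{\mathfrak g/\mathfrak m}|=[J\gamma J:J]$. So $\varphi$ carries the uniform probability measure on $J\times\gamma J_M$ to $e_J\star\delta_\gamma\star e_J$.

The map $V^J\to(V_U)^{J_M}$ is onto, by Jacquet's lemma. It intertwines $e_J\star\delta_\gamma\star e_J$ with $\gamma$. On $V^J$ the $i$-th power of this operator is $\pi(\gamma^i)$ composed with the average over $\gamma^{-i}J^+\gamma^i$. These groups exhaust $U$, so the operator is nilpotent on the kernel. Hence $\theta$ and the character of $\pi_U$ have the same average over $\gamma J_M$. This holds for all $\gamma$ and $n$, which proves the claim.

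The module $\pi_U$ has finite length. If $\mathbf M$ is a torus, its character is locally constant. Otherwise $\epsilon(\mathbf M)\ge\epsilon(\bG)$ by \eqref{eps}, and the first case, applied to $M$, shows that $\theta$ is in $L^s$ near $g_0$. Since $\varphi$ is a submersion, so is $\Theta_\pi$.
\end{proof}

\section{Index of notation}

\noindent
\begin{tabular}{ll@{\qquad\qquad}ll}
$D$, $G[R]$, $I$, $J_n$, $e_F$ & \S2.1 & $O_R(g,\Omega)$ & \eqref{orb}\\
$C(F)$, $\Sigma_m$, $\tau_C$ & \S2.2 & $\epsilon(\bG)$ & \eqref{eps}\\
$u_m$, $z_m$ & \eqref{partial} & $\cd_m$ & \S\ref{sublevel}\\
$\DD^{\cC}$, $h$, $\ell$, $\sigma$ & \S1 & $\mu_g$ & \S6.1
\end{tabular}

\end{document}
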